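\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}[section]
\newenvironment{proof}{\trivlist\item[\hskip\labelsep{\bf Proof.}]}{\hfill$\square$\endtrivlist}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\title{Uniform extension of multiplier maps and rigidity of some quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f_c(z)=z^2+c$ be infinitely renormalizable, with periods $n_m$ and rotation numbers $p_m/q_m$. We prove that the Mandelbrot set is locally connected at $c$ if $\limsup q_m/n_m>0$, whatever the types of the renormalizations. This replaces an exponential growth condition of Levin by a linear one, and covers the quadratic growth condition of Cheraghi and Shishikura. The main step is to show that the inverse of the multiplier map of every hyperbolic component extends to one fixed disk $|\rho|<1+\epsilon$. This answers a question of Belova and Gorbovickis. We also obtain that satellite components are uniform quasidisks and that the squares of the diameters of all hyperbolic components are summable.
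\end{abstract}

\section{Introduction}

\begin{theo}\label{mlc}
Let $f(z)=z^2+c_0$, and let $n_1<n_2<\dots$ be integers such that every $f^{n_m}$ is simply renormalizable. Let $p_m/q_m$, in lowest terms, be the rotation number of the separating fixed point of this renormalization. If
\begin{equation}\label{cond}
\limsup_{m\to\infty}\frac{q_m}{n_m}>0,
\end{equation}
then $c_0$ belongs to the boundary of the Mandelbrot set $M$, and $M$ is locally connected at $c_0$.
\end{theo}

The renormalizations may be primitive or satellite, and $\{n_m\}$ may be any subsequence of the renormalization periods. Nothing is assumed about the numerators $p_m$ or about the remaining levels.

By the work of Yoccoz \cite{H}, the conjecture that $M$ is locally connected (MLC) is open only at infinitely renormalizable parameters. It has been proved for many of them through a priori bounds and renormalization theory: see \cite{Ly,Ka,KL,KKL} for primitive combinatorics, \cite{DL1,DL2} for bounded satellite combinatorics, and the survey \cite{Du}. Those theorems restrict the combinatorics at every deep level.

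The results closest to ours allow maps without a priori bounds. Levin \cite[Theorem 1]{L2} obtained the conclusion of Theorem~\ref{mlc} under the condition
$$\limsup n_m^{-1}\log|p_m|>0,$$
and for satellite renormalizations under $\limsup n_m^{-1}\log q_m>0$. For cascades of satellite bifurcations with small $p_m/q_m$, his Theorem 7 needs $\limsup q_m/n_m^2>0$, among other conditions. Cheraghi and Shishikura \cite{CS} treat satellite cascades in which the continued fraction entries of the $p_m/q_m$ are large and grow at least quadratically. In their class $q_{m+1}\ge q_m^2$ and $n_{m+1}=n_mq_m$, so $q_m/n_m$ does not decrease. Thus each of these hypotheses implies (\ref{cond}).

As in \cite{L1,L2}, we continue the inverse $\psi_W$ of the multiplier map of a hyperbolic component $W$ across the unit circle. For period $n$, the extension found in \cite{L1} has width of order $n4^{-n}$. We show that the width does not depend on the period.

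\begin{theo}\label{ext}
There exists $\epsilon>0$ such that, for every hyperbolic component $W$, the map $\psi_W$ extends holomorphically to the disk $\{|\rho|<1+\epsilon\}$. If $W$ is a satellite component, the extension is univalent. If $W$ is primitive, with root $c_W$, then $\psi_W=c_W+\phi^2$ with $\phi$ univalent in this disk.
\end{theo}

Belova and Gorbovickis \cite{BG} asked whether the critical values of the multiplier maps stay away from the unit disk uniformly in the period. Theorem~\ref{gap} below says that they do. Theorem~\ref{ext} shows that satellite components are uniform quasidisks, which is a part of Conjecture 1.2 of \cite{Du}. It also gives $\sum_W(\diam W)^2<\infty$ and the order of magnitude of every satellite in terms of its parent (Corollary~\ref{size}). To our knowledge, it was not known that $\diam W\to0$ as the period grows.

One would like to replace (\ref{cond}) by $\limsup q_m=\infty$. We have not been able to do so. The period enters our estimate of limbs only through the Yoccoz inequality (\ref{yoccoz}). Nor do we prove the part of the conjecture in \cite{Du} that compares $W$ with its small copy of $M$, which would imply MLC. We do not study local connectivity of Julia sets here.

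Our starting point is Levin's identity \cite{L1}, which produces an invariant quadratic differential at a critical point of a multiplier. The loss of mass of such a differential under pushing forward is a familiar tool \cite{DH2,Ep,Ts,L1}. In \cite{L1} the loss is estimated near infinity, at the cost of a factor exponential in $n$. We look instead near a typical point of the cycle. There are $n$ points, and only $O(n)$ zeros, poles and critical values that can obstruct the argument. So a lemma of Benjamini--Schramm type \cite{BS} lets us pass to a limit as $n\to\infty$.

Section~\ref{mult} states the results on multipliers and deduces the bounds for components and limbs. Theorem~\ref{mlc} is derived in Section~\ref{rig}. Section~\ref{neutral} contains the Main Lemma, and Section~\ref{extpr} the proof of Theorem~\ref{ext}. The counting lemma is proved in the Appendix.

We write $B(a,r)$ for the open disk of center $a$ and radius $r$. Periods are exact. The letters $C,K$ denote absolute constants, and $x\asymp y$ means $y/C\le x\le Cy$.

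\section{Multipliers}\label{mult}

\subsection{Hyperbolic components}

We use the following known facts; see \cite{DH1,Mi,H} and the summary in \cite[Section 2]{L2}. Let $W$ be a hyperbolic component of period $n$.

The multiplier $\rho_W$ of the attracting cycle maps $W$ conformally onto $B(0,1)$ and extends to a homeomorphism of the closures. Its inverse is $\psi_W$, and $c_W=\psi_W(1)$ is the root. Different components have different roots. The map $\psi_W$ is analytic at $1$. If $W$ is a satellite, then $\psi_W'(1)\ne0$. If $W$ is primitive, then $\psi_W'(1)=0\ne\psi_W''(1)$.

For $p/q\in(-1/2,1/2]\setminus\{0\}$ in lowest terms, a satellite component $W(p/q)$ of period $nq$ and a limb $L(W,p/q)\supset W(p/q)$ are attached to $W$ at $\psi_W(e^{2\pi ip/q})$. By \cite{GM},
\begin{equation}\label{guck}
|\psi_{W(p/q)}'(1)|=q^{-2}\,|\psi_W'(e^{2\pi ip/q})|.
\end{equation}
The function $\rho_W$ is holomorphic in the wake $W^*$, a domain containing $\overline W\setminus\{c_W\}$ and all the limbs of $W$. The Yoccoz inequality states that, for $c\in L(W,p/q)$ and a suitable branch of the logarithm,
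\begin{equation}\label{yoccoz}
\Big|\log\rho_W(c)-2\pi i\frac pq-\frac{n\log2}{q}\Big|\le\frac{n\log 2}{q}.
\end{equation}

\subsection{Analytic extension of the multiplier}

A cycle of $f_c(z)=z^2+c$ with multiplier $\rho\neq1$ depends holomorphically on $c$, so $d\rho/dc$ is defined. Theorem~\ref{ext} will be deduced from the next statement, which is proved in Section~\ref{neutral}.

\begin{theo}\label{gap}
(a) There exists $\epsilon_0\in(0,1)$ with the following property. If $f_c$ has a cycle of period $n$ with multiplier $\rho\ne1$ and $1\le|\rho|<1+\epsilon_0$, then $d\rho/dc\ne0$, and $f_c$ has no superattracting cycle of period $n$.

(b) For every $\theta>0$ there exists $\delta>0$ with the following property. If $f_c$ has an attracting cycle, and another cycle of the same period with multiplier $\rho$ and $|\rho|<1+\delta$, then $|\rho-1|<\theta$.
\end{theo}

Theorem~\ref{ext} and the Koebe distortion theorem give, for $|\rho|\le1+\epsilon/2$,
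\begin{equation}\label{der}
|\psi_W'(\rho)|\asymp
\begin{cases}
\diam W,& W\text{ satellite},\\
|1-\rho|\diam W,& W\text{ primitive}.
\end{cases}
\end{equation}

\begin{coro}\label{size}
Every hyperbolic component $W$ contains a disk of radius $C^{-1}\diam W$, and $\sum_W(\diam W)^2<\infty$. Moreover,
$$\frac{\diam W(p/q)}{\diam W}\asymp\frac1{q^2}\quad(W\text{ satellite}),\qquad
\frac{\diam W(p/q)}{\diam W}\asymp\frac{|p|}{q^3}\quad(W\text{ primitive}).$$
\end{coro}
\begin{proof}
The component contains $B(\psi_W(0),|\psi_W'(0)|/4)$, and these disks are disjoint subsets of $M$. Now use (\ref{der}), and (\ref{guck}) for the last assertion.
\end{proof}

\subsection{Limbs}

The bounds for $\diam L(W,p/q)$ in \cite{L1,L2} are $C4^n/|p|$ in general and $C8^n/q$ for satellite $W$. Kapiamba \cite{Kap1,Kap2} obtained bounds quadratic in $1/q$ for certain near-parabolic limbs. The next bound holds for all components.

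\begin{theo}\label{limb}
There exists $K$ such that, if $W$ has period $n$ and $q\ge Kn$, then
$$\diam L(W,p/q)\le K\,\frac nq\,\diam W.$$
In particular, $\diam L(W,p/q)\le Cn/q$ for all $W$ and all $p/q$.
\end{theo}
\begin{proof}
Let $L=L(W,p/q)$. If $K$ is large, then by (\ref{yoccoz}) the set $\rho_W(L)$ lies in $B(0,1+\epsilon/2)$ and has diameter at most $Cn/q$. The connected set $W\cup\overline L$ then lies in one component of $\{c\in W^*:|\rho_W(c)|<1+\epsilon\}$. On this component $\psi_W\circ\rho_W=\id$, by the identity theorem. Hence $L=\psi_W(\rho_W(L))$, and (\ref{der}) gives the estimate after increasing $K$. For $q<Kn$ the last assertion is trivial.
\end{proof}

\section{Rigidity}\label{rig}

\subsection{Simple renormalization}

We use the terminology of \cite{McM}. Let $f$, $n_m$, $p_m/q_m$ be as in Theorem~\ref{mlc}, with all $q_m>2$. Fix $j$, and let $f_{\hat c}$ be the straightening of the renormalization $f^{n_j}$. For $m>j$, the parameter $\hat c$ lies in a limb $L_{j,m}=L(W_{j,m},p_m/q_m)$, where $W_{j,m}$ has period $n_m/n_j$. These limbs decrease with $m$. We need the following reduction.

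\begin{prop}[{\cite[Section 3.2, steps A--D]{L2}}]\label{red}
If $\diam L_{j,m}\to0$ as $m\to\infty$ for some $j$, then $c_0\in\partial M$ and $M$ is locally connected at $c_0$.
\end{prop}

In \cite{L2} the exponential growth hypothesis serves, in step (C2), to verify the assumption of this proposition.

\subsection{Proof of Theorem~\ref{mlc}}

After passing to a subsequence, $q_m\ge\gamma n_m$ and $q_m>2$ for all $m$ and some $\gamma>0$. Choose $j$ with $\gamma n_j\ge K$. For $m>j$ we have $q_m\ge Kn_m/n_j$, so Theorem~\ref{limb} gives
$$\diam L_{j,m}\le\diam W_{j,m}.$$
The components $W_{j,m}$ are distinct, so the right side tends to zero by Corollary~\ref{size}. Proposition~\ref{red} completes the proof.

\section{Almost neutral cycles}\label{neutral}

Throughout this section $f=f_c$ has a cycle $O$ of period $n$ with multiplier $\rho\ne1$, $1\le|\rho|\le2$, and we are in one of two cases:
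\begin{itemize}
\item[(i)] $d\rho/dc=0$, and we put $P=\emptyset$;
\item[(ii)] $f$ has an attracting cycle $P$ of period $n$.
\end{itemize}
Put $F=f^n$ and $E=O\cup P$. Note that $f$ permutes $E$ and $F$ fixes it pointwise.

\subsection{Invariant differentials}

We identify a function $A$ with the differential $A(z)dz^2$. Thus $\varphi^*A=(A\circ\varphi)(\varphi')^2$, and $f_*A=\sum\varphi^*A$, summed over the two branches $\varphi$ of $f^{-1}$. For area densities such as $|A|$ we use the same notation, with the factor $|\varphi'|^2$. The identities in the next proof are known \cite{L1,Ts}; we include the computation.

\begin{lem}\label{diff}
There is a rational function $A$ with $f_*A=A$ and $A=O(z^{-3})$ at infinity, such that $A=(z-b)^{-2}+O((z-b)^{-1})$ at each $b\in O$. Its other poles lie in $P$ and have order at most two.
\end{lem}
\begin{proof}
We have $f_*(1/z)=0$ and, for $a\ne0$,
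$$f_*\frac1{z-a}=\frac1{2a}\Big(\frac1{z-f(a)}-\frac1{z-c}\Big).$$
Write $O=\{b_k\}$ with $b_{k+1}=f(b_k)$, $k\in\Z/n\Z$. Since $\rho\ne0,1$, the system $\gamma_{k+1}=\gamma_k/(2b_k)-1/(2b_k^2)$ has a unique solution. Put
$$A_O=\sum_k\Big(\frac1{(z-b_k)^2}+\frac{\gamma_k}{z-b_k}\Big),\qquad\kappa_O=\sum_k\gamma_k.$$
The first formula and its derivative in $a$ give $f_*A_O=A_O-\kappa_O/(z-c)$. Let a dot denote $d/dc$. From $\dot b_{k+1}=2b_k\dot b_k+1$ we get
$$\gamma_{k+1}\dot b_{k+1}=\gamma_k\dot b_k-\dot b_k/b_k+\gamma_{k+1}.$$
Summing over $k$ gives $\kappa_O=\dot\rho/\rho$. In case (i), take $A=A_O$.

In case (ii), if $P$ has nonzero multiplier, define $A_P,\kappa_P$ in the same way. If $P$ is superattracting, put
$$A_P=\sum_{j=1}^n\frac1{(f^{j-1})'(c)\,(z-f^j(0))},\qquad
\kappa_P=\sum_{j=1}^n\frac1{(f^{j-1})'(c)}=\frac{\frac d{dc}f_c^n(0)}{(f^{n-1})'(c)}.$$
Again $f_*A_P=A_P-\kappa_P/(z-c)$. In both situations $\kappa_P\ne0$, because the multiplier is univalent in a hyperbolic component and centers are simple roots of $f_c^n(0)$ \cite{DH1}. Take $A=A_O-(\kappa_O/\kappa_P)A_P$.

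Finally, $f_*(z^{-1})=0$ and $f_*(z^{-2})=\frac12(z-c)^{-2}$. So $f_*A=A$ forces the coefficients of $z^{-1}$ and $z^{-2}$ at infinity to vanish.
\end{proof}

Define the densities $\nu_j=f^j_*|A|-|A|\ge0$, and put $\nu=\nu_n$.

\begin{lem}\label{loss}
We have $|\rho|>1$ and $\int_\C\nu\le2\pi n\log|\rho|$. Let $\varphi$ be a local branch of $f^{-j}$, $0\le j\le n$, and let $g,\tilde g$ be distinct local branches of $F^{-1}$. Then
\begin{align}
|\varphi^*A|+|A-\varphi^*A|&\le|A|+\nu,\label{l1}\\
|g^*A|+|\tilde g^*A|&\le|A|+\nu,\label{l2}\\
|g^*A|&\le|(f^k\circ g)^*A|+\nu\qquad(0\le k\le n).\label{l3}
\end{align}
\end{lem}
\begin{proof}
Integrate $\nu_1$ over the complement of disks of radius $t\to0$ about the double poles. The preimage of the disk about $f(b)$ consists of an almost round disk of radius $t/|2b|$ about $b$, and a disk about $-b$ whose contribution tends to zero. Hence
$$\int\nu_1=2\pi\log|\rho|+2\pi|a|\log|\lambda|\le2\pi\log|\rho|.$$
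Here $\lambda$ is the multiplier of $P$ and $a$ is the coefficient of the double poles on $P$; the term is absent if there are none.

If $\nu_1\equiv0$, then $A(-z)/A(z)$ is real, hence constant. This is impossible, since it has a zero at $b\in O$ and a pole at $-b$. So $|\rho|>1$.

Next, $\nu_{j+k}=\nu_j+f^j_*\nu_k$. Thus $\nu_j$ increases with $j$, and $\int\nu=n\int\nu_1$. Inequalities (\ref{l1}) and (\ref{l2}) hold because $A$ is the sum of its pullbacks by all branches of $f^{-j}$, while the sum of their moduli is $|A|+\nu_j$. For (\ref{l3}), put $\varphi=f^k\circ g$. Then $|g^*A|\le\varphi^*(|A|+\nu_k)$ and $\varphi^*\nu_k\le f_*^{n-k}\nu_k\le\nu$.
\end{proof}

\subsection{Main Lemma}

\begin{lem}\label{main}
Consider a sequence of maps as above, with multipliers $\rho_m$ such that $|\rho_m|\to1$. Then:

I. $\rho_m\to1$.

II. It is impossible that for every $m$ the set $P$ is empty or a superattracting cycle.
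\end{lem}

Theorem~\ref{gap} follows by applying this to a sequence of counterexamples; the case $|\rho|=1$ is excluded by Lemma~\ref{loss}.

In the proof we pass to subsequences freely, and usually omit the index $m$ on $f,n,O,P,A,\nu$. We use two classical results.

The first is Miranda's theorem \cite{Mir}: the holomorphic functions $v$ on a domain with $v\ne0$ and $v'\ne1$ form a normal family. Applied locally to $v=Q^{-1/2}$, it shows that the holomorphic functions $Q$ with
\begin{equation}\label{mir}
Q\ne0,\qquad (Q')^2\ne4Q^3
\end{equation}
form a normal family, the limit $\infty$ being allowed. Conditions (\ref{mir}) are invariant under affine pullbacks of $Q\,dz^2$.

The second is the maximal inequality \cite[Theorem 2.19]{Mat}. For a finite measure $\mu$ and a finite set $O$ in $\C$, at most $C\mu(\C)/t$ points $b\in O$ satisfy $\mu(B(b,R))>t\,\#(O\cap B(b,R))$ for some $R>0$.

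\subsection{Choice of a point of the cycle}

Steps 1--3 concern a single map.

\step{1. Scales.}
For $b\in O$, let $g_b$ be the branch of $F^{-1}$ fixing $b$. Let $d_b<\infty$ be the radius of the largest disk about $b$ on which $g_b$ is holomorphic, hence univalent. Put
$$s_b=\min\{d_b,\ \dist(b,E\setminus\{b\})\}.$$
For $0\le j\le n$, the map $\varphi=f^{n-j}\circ g_b$ is a univalent branch of $f^{-j}$ on $B(b,s_b)$. With $b'=\varphi(b)$, we claim that
\begin{equation}\label{scale}
\tfrac1{16}|\varphi'(b)|s_b\le s_{b'}\le32|\varphi'(b)|s_b.
\end{equation}
The domain $V=\varphi(B(b,s_b/4))$ contains $B(b',|\varphi'(b)|s_b/16)$ and meets $E$ only at $b'$. By the Koebe growth theorem, $g_b(B(b,s_b/4))\subset B(b,s_b)$. So $\varphi\circ g_b\circ f^j$ is defined on $V$, and it continues $g_{b'}$. This proves the left inequality. Apply it to the branch of $f^{-(n-j)}$ taking $b'$ to $b$, whose derivative is $1/(\rho\varphi'(b))$, to get the right one.

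\step{2. A common size for $A$.}
For $0<t<1$ put
$$N_b(t)=\max_{|z-b|\le ts_b}|(z-b)^2A(z)|\ge1.$$
Call $b$ \emph{good} if the integral of $\nu$ over $B(b,s_b/2)$ is at most $8\pi$. These disks are disjoint, so by Lemma~\ref{loss} fewer than $n/4$ points are not good. Let $\Theta\ge1$ be the minimum of $N_b(1/2)$ over good $b$. We claim that
\begin{equation}\label{level}
N_{b'}(1/400)\le C\Theta\qquad\text{for every }b'\in O.
\end{equation}
Let $b$ realize the minimum, and take $\varphi$ as in Step 1 with $\varphi(b)=b'$. By (\ref{l1}), the integral of $|\varphi^*A|$ over the annulus $s_b/4<|z-b|<s_b/2$ is at most $C\Theta$. The function $(z-b)^2\varphi^*A$ is holomorphic in $B(b,s_b)$. By the mean value inequality and the maximum principle, it is bounded by $C\Theta$ on $B(b,3s_b/8)$. By the Koebe distortion theorem, $|(z-b')^2A(z)|\le C\Theta$ on $\varphi(B(b,3s_b/8))$. By (\ref{scale}), this domain contains $B(b',3s_{b'}/1024)$, which proves (\ref{level}).

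\step{3. A typical point.}
Let $\Sigma$ consist of $E$, the critical values of $F$, the zeros of $A$, and the zeros of $\Theta(A')^2-4A^3$. The last function is not identically zero, as its two terms have different orders at infinity. The map $F$ has at most $n$ critical values and $\deg A\le4n$, so $\#\Sigma\le Cn$. Hence the measure
$$\mu=\sum_{z\in\Sigma}\delta_z+\frac{\nu}{\log|\rho|}\,dx\,dy$$
has mass at most $Cn$. There are absolute constants $K,K_2,K_3,\dots$ and a good point $b$ such that
\begin{equation}\label{max}
\mu(B(b,R))\le K\,\#(O\cap B(b,R))\qquad\text{for all }R>0,
\end{equation}
and such that for each integer $R\ge2$ there is a point $w_R$ with
\begin{equation}\label{bs}
\mu\big(B(b,Rs_b)\setminus B(w_R,s_b/R)\big)\le K_R.
\end{equation}
Indeed, for large $K$ the maximal inequality shows that (\ref{max}) fails for at most $n/4$ points. For large $K_R$, Lemma~\ref{count} shows that (\ref{bs}) fails for at most $2^{-R-1}n$ points. In all, fewer than $3n/4$ points are excluded.

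\subsection{The limit differential. Proof of Part I}

\step{4. Passing to the limit.}
For each $m$, choose $b$ as in Step 3. Make an affine change of coordinate so that $b=0$ and $s_b=1$; if $s_b<d_b$, arrange also that $1\in E$. In this coordinate, write $Q_m$ for the differential $A/\Theta$, and $F_m,g_m,\Sigma_m,\mu_m$ for $F,g_b,\Sigma,\mu$.

We may assume that $w_R$ converges in $\C\cup\{\infty\}$ for each $R$. By (\ref{bs}), two points of $B(0,R)$ near which the measures $\mu_m$ are unbounded lie within $2/R$ of each other. So these measures are locally bounded in $\C$ away from at most one point. Away from that point we may assume that $\Sigma_m$ converges to a discrete set. Removing this set and the exceptional point from $\C$, we get a domain $\Omega$ with countable complement. For every compact $D\subset\Omega$,
\begin{equation}\label{small}
D\cap\Sigma_m=\emptyset\ \text{ for large }m,\qquad\int_D\nu=O(\log|\rho_m|)\to0.
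\end{equation}

By Miranda's theorem, we may assume that $Q_m$ converges locally uniformly in $\Omega$ to a function $Q$ that is $0$, or $\infty$, or holomorphic without zeros. The limit $\infty$ is excluded by (\ref{level}). The functions $z^2Q_m$ are holomorphic in $B(0,1)$, and $\max_{|z|\le1/2}|z^2Q_m|\ge1$ since $b$ is good. The maximum principle, applied to circles $|z|=t\in(1/2,1)$ lying in $\Omega$, excludes the limit $0$. It also shows that $z^2Q_m\to z^2Q$ in $B(0,1)$.

\step{5. The branch $g_m$ has no singularities at bounded distance.}
We may assume that $g_m\to g$ in $B(0,1)$, where $g$ is univalent, $g(0)=0$ and $|g'(0)|=1$. By (\ref{l1}) and (\ref{small}), near $0$ we have
$$|g^*Q|+|Q-g^*Q|\le|Q|.$$
So the meromorphic function $g^*Q/Q$ takes values in $[0,1]$, and is constant. If $Q$ has order $k$ at $0$, this constant is $g'(0)^{k+2}$, which has modulus one. Therefore $g^*Q=Q$ near $0$.

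Take $R>1$ such that the circle $|z|=R$ lies in $\Omega$. Consider a path in $\Omega$ that starts near $0$, runs inside $B(0,R)$ to this circle, and then goes once around it. Cover the path by a finite chain of disks with closures in $\Omega$. For large $m$, the branch $g_m$ continues along the chain, because $\Sigma_m$ contains the critical values of $F_m$.

On each disk of the chain, $g_m^*Q_m$ is holomorphic, since $g_m(z)\in E$ implies $z\in E$. It is bounded in $L^1$ by (\ref{l1}) and (\ref{small}). By Vitali's theorem, applied to one disk after another, $g_m^*Q_m\to Q$ on all of them. If the turn around the circle changed the branch for infinitely many $m$, then (\ref{l2}) would give $2|Q|\le|Q|$ in the limit. So for large $m$ the branch returns to itself.

Let $U$ be the component of $F_m^{-1}(B(0,R))$ containing $0$. Since $F_m$ is a polynomial with no critical values on the circle, $U$ is a Jordan domain and $\partial U$ covers the circle. We have just shown that this covering has degree one. Hence $g_m$ is univalent in $B(0,R)$.

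Since $R$ is arbitrarily large, $d_b\to\infty$. We may assume $\rho_m\to\rho_\infty$. By the Koebe distortion theorem, $g_m\to z/\rho_\infty$ and $F_m\to\rho_\infty z$ locally uniformly in $\C$. Also $s_b<d_b$ for large $m$, so $1\in E$ and $F_m(1)=1$. Thus $\rho_\infty=1$. This applies to every subsequence, and Part I is proved.

\subsection{The limit vector field. Proof of Part II}

Assume now that $P$ is always empty or superattracting. We know that $F_m\to\id$, and that $F_m$ is univalent on disks $B(0,R_m)$ with $R_m\to\infty$. The points of $P$ are critical points of $F_m$, so they leave every bounded set. In particular $1\in O$.

\step{6. The first order term.}
Put $\tau_m=\max_{|z|\le1/2}|g_m(z)-z|$. Then $\tau_m\to0$, and $\tau_m\ge\frac12|1-1/\rho_m|\ge\frac14\log|\rho_m|$. Define
$$Y_m=\frac{\id-g_m}{\tau_m},\qquad X_m=\frac{F_m-\id}{\tau_m}=Y_m\circ F_m,\qquad
\eta_m=\frac1{\tau_m}\Big(1-\frac{g_m^*Q_m}{Q_m}\Big).$$
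On compact subsets of $\Omega$, the $\eta_m$ are holomorphic for large $m$. Inequality (\ref{l1}) and $\Theta\ge1$ give
\begin{equation}\label{eta}
(|\eta_m|-\re\eta_m)\,|Q_m|\le\frac{\nu}{\tau_m}\le\frac{4\nu}{\log|\rho_m|}.
\end{equation}
If $\Delta$ is a disk with center $z_0$ and closure in $\Omega$, then (\ref{eta}), (\ref{small}) and the mean value property give
$$\int_\Delta|\eta_m|\le\operatorname{area}(\Delta)\re\eta_m(z_0)+O(1).$$
So boundedness at $z_0$ implies local boundedness in $\Delta$. The $\eta_m$ are locally bounded in $\Omega\cap B(0,1/2)$, because $|Y_m|\le1$ there. Hence they are locally bounded in $\Omega$.

On a small disk in $\Omega$, let $\xi_m$ be a primitive of $\sqrt{Q_m}$. Then
$$(\xi_m\circ g_m-\xi_m)'=(\sqrt{1-\tau_m\eta_m}-1)\,\xi_m'=O(\tau_m).$$
Moreover, $|\xi_m\circ g_m-\xi_m|$ is comparable to $\tau_m|Y_m|$ on that disk. So boundedness of $Y_m$ also spreads along chains of disks through $\Omega$. By the maximum principle, $Y_m$ is locally bounded in $\C$. We may therefore assume that $Y_m$ and $X_m$ converge to an entire function $X$. By the choice of $\tau_m$, $X\not\equiv0$. In $\Omega$,
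$$\eta_m\to\eta:=2X'+XQ'/Q.$$

\step{7. Symmetries of the limit.}
Write $b_k=f^k(0)$ and $\ell_k(z)=b_k+(f^k)'(0)z$ for $0\le k<n$, and read indices modulo $n$. Each $f^k$ is univalent in $B(0,R_m)$, because $F_m$ is. So $\ell_k^{-1}\circ f^k\to\id$ locally uniformly. This limit and those below are uniform in $k$.

For $z$ in a bounded set and large $m$,
\begin{equation}\label{iff}
f^k(z)\in O\iff z\in O.
\end{equation}
Indeed, if $f^k(z)\in O$, then $F_m(z)\in O$ is fixed by $F_m$, and univalence gives $z=F_m(z)$. We may assume that $O$ converges to a closed set $\Lambda$. By (\ref{iff}), $\ell_k^{-1}(O)$ converges to $\Lambda$ too, and
\begin{equation}\label{isol}
\dist(b_k,O\setminus\{b_k\})=(1+o(1))\,|(f^k)'(0)|.
\end{equation}
The function $X$ vanishes on $\Lambda$, so $\Lambda$ is discrete. It contains $0$ and $1$.

We regard $X_m$ as a vector field, so that $\ell^*X_m=(X_m\circ\ell)/\ell'$. Then
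\begin{equation}\label{charts}
\ell_k^*X_m\to X\ \text{ in }\C,\qquad\ell_k^*Q_m\to Q\ \text{ in }\Omega.
\end{equation}
The first limit follows from $\tau_mX_m\circ f^k=f^k\circ F_m-f^k$. For the second, put $\varphi=f^k\circ g_m$. Adding (\ref{l1}) and (\ref{l3}) gives
$$|Q_m-\varphi^*Q_m|\le|Q_m|-|g_m^*Q_m|+2\nu.$$
The right side tends to zero in $L^1_{loc}(\Omega)$. So the holomorphic functions $\varphi^*Q_m$ converge to $Q$, and it remains to note that $\ell_k^{-1}\circ\varphi\to\id$.

Let $a\in\Lambda$, and take any indices $k=k_m$ with $b_k\to a$. By (\ref{isol}), $(f^k)'(0)$ is bounded. So along a subsequence $f^k\to G_a$, where $G_a(z)=\alpha z+a$. We claim that $|\alpha|=1$. If $|\alpha|<1$, then $f^k$ maps a large disk compactly into itself and has only one periodic point there, whereas $0$ and $1$ are both periodic. If $|\alpha|>1$, the same argument applies to the local inverse of $f^k$, which by (\ref{iff}) permutes the points of $O$ in a large disk.

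By (\ref{isol}), it follows that exactly one point of $O$ approaches each point of $\Lambda$, and that distinct points of $\Lambda$ are at distance at least $1$. Consequently $Q$ is meromorphic in $\C$, with poles of order at most two, all in $\Lambda$. The isometries $G_a$ commute, since iterates of $f$ do. They preserve $\Lambda$, and by (\ref{charts}) they preserve $Q$ and $X$. Put $G=G_1$. There are two possibilities.

\emph{$G$ is a rotation about a point $z_*$.} Then every $G_a$ fixes $z_*$, so $\Lambda$ lies on a circle about $z_*$. Since $G(0)=1$ and $1$ is the minimal distance in $\Lambda$, the set $\Lambda$ is a single orbit of $G$, of some length $N\ge2$. Put $u=(z-z_*)^N$.

\emph{$G(z)=z+1$.} Then every $G_a$ is a translation. The nonconstant entire function $X$ is not doubly periodic, so $\Lambda=\Z$. Put $u=e^{2\pi i\sigma z}$, where the sign $\sigma=\pm1$ is chosen in Step 8.

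In both cases we can write, on $\C\setminus\{0\}$,
$$Q\,dz^2=\hat Q(u)\frac{du^2}{u^2},\qquad X\frac\partial{\partial z}=\hat X(u)\,u\frac\partial{\partial u},\qquad
\eta=2u\hat X'+\hat X\,\frac{u\hat Q'}{\hat Q}.$$
The set $\Lambda$ projects to one point $u_0\ne0$. The function $\hat X$ is holomorphic and vanishes at $u_0$. The only possible pole of $\hat Q$ is $u_0$, and it has order at most two.

\step{8. Winding numbers.}
Let $\operatorname{w}_r$ denote the winding number about zero of a function along the circle $|u|=r$. We claim that, for some $r<|u_0|$,
\begin{equation}\label{inner}
\operatorname{w}_r(\hat Q)\ge1,\qquad\operatorname{w}_r(\hat X)\ge0.
\end{equation}

In the rotation case, $Q$ is holomorphic at $z_*$, and $X(z_*)=0$ by invariance. So $\hat Q=N^{-2}(z-z_*)^2Q$ and $\hat X=NX/(z-z_*)$ are holomorphic at $u=0$, and $\hat Q(0)=0$. This gives (\ref{inner}).

In the translation case we return to the maps of the sequence. Let $l$ be the index with $b_l=1$. For each fixed $j\in\Z$,
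$$\ell_k^{-1}(b_{k+jl})\to j,\qquad\ell_k^{-1}\circ\ell_{k+jl}\to z+j.$$
Consider the segments $e_k=[b_k,b_{k+l}]$. Suppose that $|e_{k'}|\le|e_k|$ and $\dist(e_k,e_{k'})\le|e_k|$. Then $\ell_k^{-1}(b_{k'})\in B(0,4)$. Hence $k'=k+jl$ with $|j|\le4$, and $\ell_k^{-1}(e_{k'})$ is close to $[j,j+1]$. It follows that, for large $m$, the segments form disjoint simple closed polygons.

Let $\Gamma$ be an innermost one, with $N=N_m\ge3$ vertices. There are no points of $O$ inside $\Gamma$. Since $\ell_k^{-1}\circ F_m\circ\ell_k\to\id$, we have $F_m'\to1$ uniformly on $\Gamma$. By the maximum principle, $F_m$ has no critical points inside $\Gamma$, so there are no points of $P$ there either. Thus $Q_m$ and $X_m$ are holomorphic inside $\Gamma$.

Choose $\sigma$ so that, in the charts $\ell_k$ at the vertices of $\Gamma$, the interior of $\Gamma$ lies on the side $\sigma\im z>0$. We may assume that $\sigma$ does not depend on $m$. Fix $y\in(0,1/10)$ such that the line $\im z=\sigma y$ lies in $\Omega$ and contains no zero of $X$. Put $r=e^{-2\pi y}<1=u_0$. Let $\Gamma'$ be the polygon with vertices $\ell_k(i\sigma y)$, where $b_k$ runs along $\Gamma$. The same comparison of segments shows that $\Gamma'$ is a simple closed polygon inside $\Gamma$, with the same orientation.

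Traverse $\Gamma'$ counterclockwise. In its chart, each of the $N$ edges is close to one period of the line $\im z=\sigma y$, traversed with $\arg u$ increasing. The direction of the edges turns by $2\pi$ in total. By (\ref{charts}), the winding numbers of $Q_m$ and $X_m$ along $\Gamma'$ are therefore
$$N\operatorname{w}_r(\hat Q)-2\qquad\text{and}\qquad N\operatorname{w}_r(\hat X)+1.$$
Both are nonnegative by the argument principle, and (\ref{inner}) follows.

Crossing $u_0$, we obtain in both cases
\begin{equation}\label{outer}
\operatorname{w}_r(\hat Q)\ge-1,\qquad\operatorname{w}_r(\hat X)\ge1
\end{equation}
for all $r>|u_0|$ such that the circle contains no zeros.

\step{9. The contradiction.}
By (\ref{max}),
$$\limsup_m\mu_m(B(0,R))\le K\,\#(\Lambda\cap\overline{B(0,R)}).$$
The right side is bounded in the rotation case and is $O(R)$ in the translation case. This has two consequences. First, every $G$-invariant subset of $\C\setminus\Omega$ has finite image in the $u$-plane. Second, by (\ref{eta}) and $G$-invariance,
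\begin{equation}\label{finite}
\int_{\C\setminus\{0\}}(|\eta|-\re\eta)\,\frac{|\hat Q(u)|}{|u|^2}\,d\operatorname{area}(u)<\infty.
\end{equation}

The identity $(Q')^2\equiv4Q^3$ would give $Q=(z-z_0)^{-2}$ with $z_0\in\Lambda$, which is not $G$-invariant. So by Hurwitz's theorem (\ref{mir}) holds throughout $\Omega$. The set where (\ref{mir}) fails is $G$-invariant. Hence (\ref{mir}) holds whenever $|u|>r_0$, for some $r_0>|u_0|$.

The maps $u\mapsto tu$, $t\ge1$, are affine in $z$. By Miranda's theorem, the functions $\hat Q(tu)$ form a normal family in $|u|>r_0$. So $\hat Q$ or $1/\hat Q$ is uniformly bounded on a sequence of circles tending to infinity. By the maximum principle, $\hat Q$ is meromorphic at infinity. Thus $\hat Q\sim\mathrm{const}\cdot u^\beta$, and $\beta\ge-1$ by (\ref{outer}).

Write $\eta=\sum_{k\in\Z} a_ku^k$ in $|u|>r_0$. The mean of $|\eta|-\re\eta$ on the circle $|u|=r$ is at least $|a_k|r^k-|a_0|$. If $a_k\ne0$ for some $k\ge1$, then (\ref{finite}) gives $\int^\infty r^{k+\beta-1}dr<\infty$. This is false, as $k+\beta\ge0$. So $\eta$ is bounded at infinity.

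Finally, integrate the identity
$$\Big(\hat X\sqrt{\hat Q}\,\Big)'=\frac{\eta\sqrt{\hat Q}}{2u}$$
along radii. We get $\hat X=O(|u|^{-\beta/2}+\log|u|)=O(|u|^{1/2})$. Hence $\hat X$ is holomorphic at infinity, and $\operatorname{w}_r(\hat X)\le0$ for large $r$. This contradicts (\ref{outer}). The Main Lemma and Theorem~\ref{gap} are proved.

\section{Proof of Theorem~\ref{ext}}\label{extpr}

\step{A. Extension.}
The pairs $(c,O)$, where $O$ is a cycle of $f_c$ of period $n$ with multiplier $\rho\ne1$, form a Riemann surface with local coordinate $c$. Put $D^*=B(0,1+\epsilon_0)\setminus\{1\}$.

The function $\rho$ is proper over $D^*$. Indeed, periodic points satisfy $|z|\le\frac12+\sqrt{\frac14+|c|}$. If $|\rho|\le2$, some point of the cycle has $|z|\le1$, and this bound applied to $z^2+c$ gives $|c|<4$. Also, points of a cycle cannot collide in a limit unless $\rho\to1$. The function $\rho$ has no critical points over $B(0,1)$, and by Theorem~\ref{gap}(a) it has none over the rest of $D^*$. So it is a finite covering over $D^*$.

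Take the component of this covering that contains $W$, and let $d$ be its degree. It is a punctured disk, and the bounded function $c$ has a limit at the puncture. Its $d$ sheets over $B(0,1)$ project to $d$ different hyperbolic components, all having this limit as their root. Hence $d=1$, and $\psi_W$ extends holomorphically to $B(0,1+\epsilon_0)$. For $\rho\in D^*$, the map $f_{\psi_W(\rho)}$ has a cycle of period $n$ with multiplier $\rho$, and $\psi_W'(\rho)\ne0$.

\step{B. Compactness.}
Every repelling cycle of period $n$ moves holomorphically over $W$, and the logarithm of the modulus of its multiplier is a positive harmonic function there. At the center of $W$ this function is at least $\log(1+\epsilon_0)$, by Theorem~\ref{gap}(a). By Harnack's inequality, on $\psi_W(B(0,1/2))$ it is at least $\log(1+\epsilon_1):=\frac13\log(1+\epsilon_0)$.

Therefore $\psi_W(\rho)\notin\psi_W(B(0,1/2))$ for $1/2<|\rho|<1+\epsilon_1$. In this annulus the functions
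$$\Psi_W=\frac{\psi_W-\psi_W(0)}{\psi_W'(0)}$$
omit $B(0,1/8)$. By Koebe's theorem they are also locally bounded in $B(0,1)$. By Montel's theorem they form a locally bounded family in $B(0,1+\epsilon_1)$.

\step{C. Univalence.}
Suppose that no $\epsilon$ works. Then there are components $W_m$, all satellite or all primitive, for which the assertion fails with $\epsilon=1/m$. We may assume that $\Psi_{W_m}\to\Psi$, where $\Psi'(0)=1$.

The map $\Psi$ is injective on $\overline{B(0,1)}$. Otherwise $\Psi(\zeta)=\Psi(\zeta')$ for two distinct points of this disk, and we may assume $\zeta\ne1$. Choose $\lambda_m\to\zeta'$ with $|\lambda_m|<1$. By Hurwitz's theorem, there are $\rho_m\to\zeta$ with $\psi_{W_m}(\rho_m)=\psi_{W_m}(\lambda_m)$. The corresponding polynomial has an attracting cycle, and a second cycle of the same period with multiplier $\rho_m$. This contradicts Theorem~\ref{gap}(b).

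In the satellite case the functions $\Psi_{W_m}'$ have no zeros, so neither has $\Psi'$. Hence $\Psi$ is univalent in a disk larger than $B(0,1)$. On a slightly smaller disk, still of radius greater than $1$, so is $\Psi_{W_m}$ for large $m$. This is a contradiction.

In the primitive case, each $\Psi_{W_m}'$ has a simple zero at $1$ and no other zeros, and the same is true of $\Psi'$. So in a disk larger than $B(0,1)$, the only zero of $\Psi-\Psi(1)$ is a double zero at $1$. A square root of this function is holomorphic there. On $\overline{B(0,1)}$ it is injective and has nonzero derivative, so it is univalent in a larger disk. For large $m$, on a fixed disk of radius greater than $1$, the functions $\Psi_{W_m}-\Psi_{W_m}(1)$ likewise vanish only at $1$. Suitable square roots of them converge to that of $\Psi-\Psi(1)$, and hence are univalent on such a disk. This is again a contradiction, and Theorem~\ref{ext} is proved.

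\section{Appendix: a counting lemma}

The following is a version for measures of Lemma 2.3 of Benjamini and Schramm \cite{BS}.

\begin{lem}\label{count}
Let $\mu$ be a finite measure on $\C$, let $O\subset\C$ be finite, and let $0<s_b\le\dist(b,O\setminus\{b\})$ for $b\in O$. For $R\ge2$ and $t>0$, the number of points $b\in O$ such that
$$\mu\big(B(b,Rs_b)\setminus B(w,s_b/R)\big)>t\qquad\text{for every }w\in\C$$
is at most $C_R\,\mu(\C)/t$, where $C_R$ depends only on $R$.
\end{lem}
\begin{proof}
Let $b$ be such a point. Cover $B(b,Rs_b)$ by $N=N(R)$ disks of radius $s_b/(10R)$ with centers in it. One of them, $\Delta_b$, has mass greater than $t/N$. Take its center as $w$. Then we find a second one, $\Delta_b'$, with mass greater than $t/N$ and at distance at least $s_b/(2R)$ from $\Delta_b$. Put $U_b=B(b,2Rs_b)$.

Say that two such points $b,b'$ with $s_{b'}\le s_b$ conflict if $|b-b'|\le4Rs_b$ and $s_{b'}>s_b/(100R^2)$. The disks $B(b,s_b/2)$ are disjoint, so the number of points in conflict with a given one is bounded in terms of $R$. Hence there is a set $S$ without conflicts that contains a proportion of our points bounded below in terms of $R$. Suppose that $b,b'\in S$ are distinct, $s_{b'}\le s_b$, and $U_{b'}$ meets $\Delta_b$ or $\Delta_b'$. Then $\diam U_{b'}\le s_b/(25R)$. So $U_{b'}$ lies in $U_b$ and meets only one of these two disks.

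Process the points of $S$ in order of decreasing $s_b$. We maintain a family of disjoint disks, initially empty, such that each unprocessed $U_{b'}$ meets at most one member. At the point $b$, delete the member that meets $U_b$, if there is one, and add $\Delta_b$ and $\Delta_b'$. By the previous paragraph the property persists, and the family gains at least one disk. In the end there are at least $\#S$ disjoint disks, each of mass greater than $t/N$. Thus $\#S\le N\mu(\C)/t$.
\end{proof}

\end{document}
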